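\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Asymptotic Freedom for Noncommutative Four-Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a functional integral for the Einstein-Hilbert action with positive cosmological constant over the conformally flat metrics of the noncommutative torus $\T_\theta^4$, coupled to scalar matter. When the Weyl factor is written as $\phi^*\phi$, with $\phi$ a column of $m$ elements of the algebra, this is a quartic field theory with negative coupling. For almost every $\theta$, every $m\geq10$ and small coupling, we prove that the regularized measures, restricted to a ball in a Besov space, converge as the ultraviolet cutoff is removed. Three counterterms suffice, in spite of ultraviolet-infrared mixing. The limit is a translation invariant probability measure, singular with respect to every Gaussian measure with the same symmetries. It is asymptotically free, and the decay of its running coupling can be read off from almost every sample. The construction is nonperturbative.
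\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The local geometry of noncommutative tori is accessible through spectral invariants. Following the Gauss-Bonnet theorem of \cite{CT}, the scalar curvature of conformally flat metrics was computed in dimension two in \cite{CM,FK2}, and in dimension four by Fathizadeh and Khalkhali \cite{FK}. The last paper also introduces a noncommutative residue and an Einstein-Hilbert action for $\T^4_\theta$, and proves that this action has a fixed sign on the conformal class. In the spectral approach to gravity \cite{CC} such an action is meant to be the exponent of a functional integral. One would like to know whether the integral exists, and whether noncommutativity helps it to exist.

On a four-dimensional conformal class the Einstein-Hilbert action with a cosmological term is a quartic functional, so this is a question of constructive field theory in the critical dimension. With positive coupling, the commutative one-component lattice model has only Gaussian scaling limits \cite{ADC}. With negative coupling the model is formally asymptotically free \cite{Sy}. Its planar diagrams were summed by 't~Hooft and Rivasseau \cite{tH,Ri}, and a hierarchical version was constructed as a complex integral in \cite{GK}. See \cite{Ko,Dyn} for recent work in the commutative case.

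On a noncommutative space there is the further obstacle of ultraviolet-infrared mixing \cite{MRS}. On Moyal space it can be removed by an oscillator potential, at the cost of translation invariance \cite{GW}. On $\T^4_\theta$ it becomes a problem of small divisors. Gayral, Iochum and Vassilevich \cite{GIV} computed the one-loop divergences for Diophantine $\theta$ and found that products of traces are needed as counterterms (see also \cite{GJKW}). D'Ascanio, Pisani and Vassilevich \cite{DPV} analysed the two-loop self-energy of a real field and gave evidence for renormalizability. These are the closest earlier works. As far as we know, the cutoff had not been removed from a quartic model on $\T_\theta^4$, even in perturbation theory to all orders.

Here we remove it nonperturbatively. Let $\tau$ be the canonical trace, $\triangle$ the flat Laplacian, and $\phi$ a column of $m\geq10$ elements of the algebra. We consider the measures
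\[
\frac1{Z_T}\,1_{\|\phi\|_*\leq R}\,
\exp\Big(-\tau(\phi^*(\triangle+1+\kappa_T)\phi)-\frac{\lambda_T}2\tau((\phi^*\phi)^2)-\frac{f_T}2\tau(\phi^*\phi)^2\Big)\,d\phi,
\]
with frequencies cut off smoothly at $e^T$, where $\|\cdot\|_*$ is the norm of $B^{-1}_{\infty,\infty}$. For almost every $\theta$ we find real $\kappa_T,\lambda_T,f_T$, with
\[
\lambda_T\sim-\frac1{2\pi^2(m+1)\,T},
\]
for which these measures converge as $T\to\infty$ (Theorem \ref{main}). Under the limit, the four-point function at frequency $e^n$ is almost surely asymptotic to an explicit constant divided by $n$ (Theorem \ref{af}). The interaction therefore survives at all scales, and the limit is singular with respect to the free field.

Since $\lambda_T<0$, the integral diverges unless its domain is restricted, as for the focusing Gibbs measures of \cite{LRS}. What we construct is thus a metastable phase. Noncommutativity is what makes the restriction mild. For $\theta=0$ the free field has $\|\phi\|_*=\infty$ almost surely. For our $\theta$ this norm has Gaussian tails, and almost every sample stays away from the boundary of the ball at all sufficiently high frequencies. We integrate over one conformal class only, and we make no claim of reflection positivity.

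The proof solves Polchinski's equation \cite{Po} by a fixed point argument, as Duch did for the Gross-Neveu model \cite{Du}. The measure is then recovered from a stochastic equation in the scale, following ideas of \cite{BG,DFG}. That a twist suppresses nonplanar diagrams goes back to \cite{GO}, and weighted norms on trace polynomials are familiar from matrix models \cite{GM}. The new tool is a calculus of chord diagrams which is uniform in the degree and tolerates the small divisors. In it the Wick contraction of a polynomial of degree $r$ costs $O(r)$ instead of $O(r^2)$, up to a term which decays like a power of the frequency.

Section \ref{S2} describes the action and its regularization. Section \ref{S3} develops the calculus of diagrams. In Section \ref{S4} we compute the beta function and construct the effective potential. The two main theorems are proved in Section \ref{S5}.

\section{Noncommutative Four-Tori and the Action}\label{S2}

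This section fixes the arithmetic condition on $\theta$, derives the action from the noncommutative residue, and defines the regularized measures.

\subsection{The algebra and its small divisors.}

Let $\theta$ be a real skew-symmetric $4\times4$ matrix. The algebra $C(\T^4_\theta)$ is generated by unitaries $U_p$, $p\in\Z^4$, with $U_pU_q=e^{\pi ip\cdot\theta q}U_{p+q}$, and its trace is $\tau(U_p)=\delta_{p,0}$. The torus $\T^4=\R^4/2\pi\Z^4$ acts by $\alpha_x(U_p)=e^{ip\cdot x}U_p$, with generators $\delta_j$, and $\triangle=\sum\delta_j^2$. We write $|x|$ for the distance to $0$ in $\T^4$, and $dx$ for the Haar probability measure. The automorphism $U_p\mapsto U_{-p}$ is called the flip. With $y_p=2\pi\theta p\in\T^4$ we have
\begin{equation}\label{comm}
U_kU_pU_k^*=e^{ik\cdot y_p}U_p=\alpha_{-y_k}(U_p).
\end{equation}
We assume throughout that for some $c,\sigma>0$,
\begin{equation}\label{dioph}
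|y_p|\geq c\,|p|^{-1}\big(\log(2+|p|)\big)^{-\sigma},\qquad p\in\Z^4\setminus\{0\}.
\end{equation}

\begin{lemma}\label{count}
Almost every $\theta$ satisfies \eqref{dioph} with $\sigma=1$. If \eqref{dioph} holds, then for $t\geq0$, $u\geq1$, $q\in\Z^4$ and $z\in\T^4$,
\[
\sum_{|p-q|\leq ue^t}(1+e^t|z+y_p|)^{-6}\leq Cu^4(1+t)^{4\sigma}.
\]
\end{lemma}

\begin{proof}
Write $p=dp'$ with $p'$ primitive. If the entries of $\theta$ above the diagonal are independent and uniform modulo $1$, then $\theta p$ is uniform on the subtorus $p^\perp/(p^\perp\cap\Z^4)$ of $\R^4/\Z^4$. This subtorus has volume $|p'|$. For $\eta<1/|p|$ it meets the $\eta$-ball about $0$ in a single three-dimensional ball, so the probability of the $\eta$-ball is $C\eta^3/|p'|$. These probabilities are summable for $\eta=(|p|\log(2+|p|))^{-1}$, and almost surely no $y_p$ with $p\neq0$ vanishes. The Borel-Cantelli lemma gives the first claim.

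For the second, cover the range of summation by $Cu^4$ cubes of side $e^t$. Within a cube the points $y_p$ are separated by $c'e^{-t}(1+t)^{-\sigma}$. Hence at most $C2^{4j}(1+t)^{4\sigma}$ of them lie within $2^je^{-t}$ of $-z$. Now sum over $j\geq0$.
\end{proof}

A function $v$ on $\Z^4$ acts as the multiplier $v(\delta)U_p=v(p)U_p$, and we often write $va$ for $v(\delta)a$. If $v$ is the Fourier transform of a measure on $\T^4$, then $v(\delta)$ is an integral of translations, with norm at most the total variation of the measure. By Poisson summation, for $v$ in a bounded subset of $C_c^\infty(\R^4)$ and every $L$,
\begin{equation}\label{poisson}
\Big|\sum_pv(e^{-t}p)e^{ip\cdot x}\Big|\leq C_L\,e^{4t}(1+e^t|x|)^{-L},\qquad t\geq0.
\end{equation}
In particular the multipliers $v(e^{-t}\delta)$ are uniformly bounded.

\subsection{The Einstein-Hilbert action.}

A field is a column $\phi=(\phi_1,\dots,\phi_m)$ with $\phi_a=\sum_p\hat\phi_a(p)U_p$. For a smooth field put $\phi^*\phi=\sum_a\phi_a^*\phi_a$ and $\|\phi\|=\|\phi^*\phi\|^{1/2}$. Let $D=\sum\gamma_j\delta_j$ be the flat Dirac operator, $D^{-1}$ its partial inverse, and
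\[
L_\phi=\phi^*D^{-1}\phi D^{-1}.
\]
If $\phi=(k,0,\dots,0)$ with $k=e^{-h/2}$, then modulo smoothing operators $L_\phi$ is conjugate to the inverse square of $k^{-1/2}Dk^{-1/2}$, the Dirac operator of the metric with Weyl factor $e^{-h}$. As in \cite{Ka,KW}, the residues of $L_\phi$ and $L_\phi^2$ are multiples of the Einstein-Hilbert action and of the volume (cf. \cite{Si}). The residue is that of \cite{FK}: one integrates over $\mathbb S^3$ the trace of the component of order $-4$ of the symbol.

\begin{lemma}
We have $\mathrm{res}(L_\phi)=-4\pi^2\tau(\phi^*\triangle\phi)$ and $\mathrm{res}(L_\phi^2)=8\pi^2\tau((\phi^*\phi)^2)$.
\end{lemma}

\begin{proof}
Let $s(\xi)=\sum\gamma_j\xi_j/|\xi|^2$. The symbol of $L_\phi$ has leading part $\phi^*\phi|\xi|^{-2}$, which gives the second formula. Its part of order $-4$ is $\frac12\sum\phi^*\delta_i\delta_j(\phi)\,(\partial_i\partial_js)s$. Since $\sum\partial_i^2s=-4s/|\xi|^2$, rotation invariance gives $\int_{\mathbb S^3}\mathrm{tr}((\partial_i\partial_js)s)=-8\pi^2\delta_{ij}$.
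\end{proof}

Our classical action is therefore $\tau(\phi^*\triangle\phi)+\frac\lambda2\tau((\phi^*\phi)^2)$. For $\theta=0$, write $\phi=kv$ with $k>0$ and $|v|=1$, and let $g=k^2dx^2$. The action becomes
\[
(2\pi)^{-4}\int\Big(\frac16\mathrm{Scal}_g+|dv|_g^2+\frac\lambda2\Big)\,d\mathrm{vol}_g.
\]
It describes the conformal factor coupled to a sphere valued field, and $\lambda<0$ corresponds to a positive cosmological constant. The overall sign is the one which makes the kinetic term positive. The action in \cite{FK} comes from the Laplacian on functions instead of the Dirac operator. For $\phi=(k,0,\dots,0)$ the two Einstein-Hilbert terms are proportional when $\theta=0$, and they are ordered differently in general.

We shall use the polynomials
\[
P_0=\tau(\phi^*\phi),\qquad P_1=\tau((\phi^*\phi)^2),\qquad P(g)=\tfrac12(\lambda P_1+fP_0^2),
\]
where from now on $g=(\lambda,f)\in\R^2$.

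\subsection{The regularized measures.}

Fix a nonincreasing function $\chi\geq0$ with smooth square root, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $\langle p\rangle=(1+|p|^2)^{1/2}$, $\chi_t(p)=\chi(e^{-t}\langle p\rangle)$, $\chi_\infty=1$, and
\[
\|\phi\|_*=\sup_{t\geq0}e^{-t}\|\chi_t\phi\|.
\]
Let $\gamma_T$ be the law of the field whose coefficients are independent centered complex Gaussians with $\E|\hat\phi_a(p)|^2=\chi_T(p)\langle p\rangle^{-2}$.

\begin{definition}
For $T<\infty$, $R>0$ and real $\kappa_T,\lambda_T,f_T$, the regularized measure is the probability measure
\[
d\nu_T=Z_T^{-1}\,1_{\|\phi\|_*\leq R}\;e^{-\kappa_TP_0-P(\lambda_T,f_T)}\,d\gamma_T.
\]
\end{definition}

For $T\in[1,\infty]$ we decompose the covariance by means of $C_t=\chi_t\chi_T\langle p\rangle^{-2}$. Then $C_0=0$, and $\dot C_t\geq0$ is supported in $e^t/2\leq\langle p\rangle\leq e^t$. It does not depend on $T$ for $t\leq T-1$, and it vanishes for $t\geq T+1$. By \eqref{poisson} its kernel $c_t(x)=\sum_p\dot C_t(p)e^{ip\cdot x}$ satisfies
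\begin{equation}\label{kernel}
|c_t(x)|\leq Ke^{2t}(1+e^t|x|)^{-8},\qquad\int|c_t(x)|(1+e^t|x|)^2dx\leq Ce^{-2t}.
\end{equation}
Constants may depend on $\theta,m,\chi$, but never on $T$.

Let $E_t$ be the space of fields with frequencies $|p|\leq e^t$. Note that $\dot C_s$ vanishes on $E_t$ for $s\geq t+2$. Let $B_t\in E_t$ be the continuous Gaussian process with independent increments and covariance $\chi_t\langle p\rangle^{-2}$. Then $B_t^T=\chi_T^{1/2}B_t$ has covariance $C_t$. With $\partial_{a,p}=\partial/\partial\hat\phi_a(p)$, set
\[
\cD_tF=\sum_{a,p}\dot C_t(p)\,\partial_{a,p}\bar\partial_{a,p}F,\qquad
\cQ_t(F,F')=\frac12\sum_{a,p}\dot C_t(p)\big(\partial_{a,p}F\,\bar\partial_{a,p}F'+\bar\partial_{a,p}F\,\partial_{a,p}F'\big).
\]
These operators act on functions on $E_t$, and Polchinski's equation is $\partial_tV=-\cD_tV+\cQ_t(V,V)$. We write $\nabla F$ for the field with Fourier coefficients $\bar\partial_{a,p}F$.

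\section{A Calculus of Diagrams}\label{S3}

We now introduce a class of polynomials which is stable under $\cD_t$ and $\cQ_t$, estimate these operations, and isolate the divergent parts in degrees two and four.

\subsection{Diagrams and their norms.}

\begin{definition}
A diagram $\Gamma$ of even degree $r$ consists of letters placed around a circle, and of finitely many disjoint chords with end points between the letters.
\begin{enumerate}
\item There are $r$ field letters $\alpha_x(\phi_a^*)$ or $\alpha_x(\phi_a)$, and finitely many constant letters $U_p$ whose indices add up to zero.
\item The chords cut the disc into faces. The field letters of each face, read cyclically, fall into consecutive pairs $\alpha_x(\phi_a^*),\alpha_{x'}(\phi_a)$. The index of each pair is summed.
\item Each chord carries a marked side, a point $z\in\T^4$, and the Fourier transform $\mu$ of a measure on $\T^4$ of total variation at most $1$.
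\end{enumerate}
The value $\Gamma(\phi)$ is obtained by expanding the field letters in Fourier series, taking the trace of the product of all letters, and inserting for each chord the factor $\mu(p)$, where $p$ is the total frequency on its marked side. We call $\Gamma$ adapted to the scale $t$ if each chord satisfies
\begin{equation}\label{adapted}
|\mu(p)|\leq(1+e^t|z+y_p|)^{-8},\qquad p\in\Z^4.
\end{equation}
\end{definition}

The total frequency under the trace is zero, so the marked side can be switched by passing to $\mu(-p)$ and $-z$. The chord with $\mu=1_{\{0\}}$ and $z=0$ is adapted to every scale and splits the trace into a product. Thus $P_0$, $P_1$ and $P_0^2$ are diagrams.

The size $\ell$ and the weight $\omega$ of a diagram are
\[
\ell=\max_{\text{field letters}}|x|+\max_{\text{chords}}|z|+\sum_{\text{constant letters}}|y_p|,\qquad
\omega=\Big(\sum_jr_j^3\Big)\prod_jr_j^{-2}.
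\]
Here $r_j>0$ are the numbers of field letters in the faces which contain any, and $\omega=1$ if $r=0$. Note that $\omega\geq e^{-r}$.

A \emph{formal polynomial} of degree $r$ at scale $t$ is a complex measure $F$ on the diagrams of degree $r$ adapted to $t$, with
\[
\|F\|_t=e^{(r-4)t}\int\omega\,(1+e^t\ell)^2\,d|F|<\infty.
\]
Its value is $F(\phi)=\int\Gamma(\phi)\,dF(\Gamma)$. Diagrams form a standard Borel space, with the topology of pointwise convergence on the functions $\mu$. All operations below are defined on single diagrams by Borel formulas and extended by integration. Measurability and integrals of families of measures are understood setwise. Clearly
\begin{equation}\label{scaling}
\|F\|_t\leq e^{-(r-4)(s-t)}\|F\|_s,\qquad t\leq s.
\end{equation}

Each chord averages translations of the letters on one of its sides, so $\Gamma(\phi)$ is an average of traces of products. Estimate each letter in operator norm. For $r\geq2$, $u\geq1$ and $\|\phi\|,\|\phi'\|\leq ue^t$ this gives
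\begin{equation}\label{eval}
e^{-4t}|F(\phi)|+e^{-3t}\|\nabla F(\phi)\|+e^{-2t}\frac{\|\nabla F(\phi)-\nabla F(\phi')\|}{\|\phi-\phi'\|}\leq3r^2(meu)^r\|F\|_t.
\end{equation}
For $r=0$ we have $|F|\leq e^{4t}\|F\|_t$. The conjugate $\bar F$ is represented by the reflected diagrams, with the same norm.

We denote by $\cP_t^r$ the real Banach space of formal polynomials of degree $r$ at scale $t$ whose value on $E_t$ is real and flip invariant.

\subsection{Contractions.}

\begin{proposition}\label{ops}
The operators $\cD_t$ and $\cQ_t$ on $E_t$ lift to a linear and a symmetric bilinear operation on formal polynomials at scale $t$. If $F,F'$ have degrees $r,r'\geq2$, then
\[
\|\cD_tF\|_t\leq C(r+r^8e^{-3t})\|F\|_t,\qquad\|\cQ_t(F,F')\|_t\leq C(r+r')\|F\|_t\|F'\|_t,
\]
with $C$ independent of the degrees.
\end{proposition}

\begin{proof}
If $\dot C_t=0$ we take both lifts to be zero. In general, both operators are sums of contractions. A contraction replaces a letter $\alpha_x(\phi_a)$ by $e^{ik\cdot x}U_k$ and a letter $\alpha_{x'}(\phi_b^*)$ by $e^{-ik\cdot x'}U_k^*$, sets $a=b$, and sums against $\dot C_t(k)$. If the two letters form a pair, their index gives a factor $m$. Otherwise their partners become a new pair. There are three cases.

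\emph{Two letters of different diagrams.} Mark the side of each chord which does not contain the contracted letter. Let $X,X'$ be the remaining words, with their chords applied. Then
\begin{equation}\label{glue}
\sum_k\dot C_t(k)e^{ik\cdot(x-x')}\tau(XU_k)\,\tau(U_k^*X')=\int c_t(y)\,\tau\big(X\alpha_{x-x'+y}(X')\big)\,dy.
\end{equation}
Up to phases, the right side is an integral of diagrams of size at most $C(\ell+\ell'+|y|)$. By \eqref{kernel} the integral contributes $Ce^{-2t}$, which is the required power of $e^t$.

Two faces with $u$ and $v$ field letters merge into one with $n=u+v-2\geq\max(u,v)$ letters, and at most $uv$ contractions do this. Write the old weights as $\Sigma\Pi$ and $\Sigma'\Pi'$, where $\Sigma$ is the sum and $\Pi$ the product in the definition of $\omega$. The new weights add up to at most
\[
\Pi\Pi'\sum_{\text{pairs of faces}}u^3v^3n^{-2}(\Sigma+\Sigma'+n^3)\leq\Pi\Pi'\,\Sigma\Sigma'\,\big(r+r'+(r+r')\big).
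\]
Here we used $u^3v^3n^{-2}\leq uv^3$ in the first term and $u^3v^3n^{-2}\leq u^3v$ in the second. This proves the bound for $\cQ_t$.

\emph{Two letters of the same face.} No chord separates them, so no old factor $\mu$ depends on $k$. By \eqref{comm} the sum over $k$ gives $c_t(x-x'+y_p)$, where $p$ is the total frequency between $U_k$ and $U_k^*$. This is $Ke^{2t}$ times a new chord with $z=x-x'$. By \eqref{kernel} it satisfies \eqref{adapted}, and its measure has total variation at most $c_t(0)/(Ke^{2t})\leq1$. The size is at most tripled.

A face with $r_j$ letters splits into faces with $u\leq v$ letters, where $u+v=r_j-2$. The weight is multiplied by at most $C(1+u)^{-2}$. For given $u$ there are at most $r_j$ such contractions. Summing over $u$ and $j$ gives the term $Cr$.

\emph{Two letters of different faces of one diagram.} Choose a chord $(\mu,z)$ which separates them, and expand it:
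\[
\tau\big(\mu(\delta)(Y)\,Y'\big)=\sum_p\mu(p)\,\tau(YU_p^*)\,\tau(U_pY').
\]
Every other chord stays within one of the two traces. On $E_t$, and for $|k|\leq e^t$, only $p$ in a fixed ball of radius $re^t$ contribute, and we discard the others. Each trace now contains one contracted letter, so \eqref{glue} applies. The result is a combination of diagrams with two more constant letters $U_p^*,U_p$, with disjoint chords, and of size at most $C(\ell+|y|+|z+y_p|)$.

By \eqref{adapted} and Lemma \ref{count} the sum over $p$ costs $Cr^4(1+t)^{4\sigma}$. The integral over $y$ and the drop in degree give $Ce^{-4t}$. Two faces merge, which multiplies $\omega$ by at most $4r^2$, and there are at most $r^2$ contractions. The total is at most $Cr^8e^{-3t}$.
\end{proof}

As a first application, the free field satisfies an operator norm bound without the logarithm of the commutative case.

\begin{corollary}\label{gauss}
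The variable $\Xi=\sup_te^{-t}\|B_t\|$ has Gaussian tails. There is a constant $K_0$ such that $\limsup_{t\to\infty}e^{-t}\|B_t\|\leq K_0$ almost surely.
\end{corollary}

\begin{proof}
Let $n\geq1$ and $Z=B_n-B_{n-1}$. The covariance of $Z$ is supported in $|p|\leq e^n$ and satisfies \eqref{kernel} at $t=n$, with larger constants. So the preceding proof applies to its contraction operator $\cD$. The diagram $F=\tau((\phi^*\phi)^n)$ has $\|F\|_n=2ne^{(2n-4)n}$, and $(2n)^8e^{-3n}$ is bounded. By Wick's formula,
\[
\E F(Z)=\frac{\cD^nF}{n!}\leq e^{4n}\frac{(Cn)^n}{n!}\|F\|_n\leq(C'e^{2n})^n.
\]
The positive element $(Z^*Z)^n$ has at most $C(ne^n)^4\leq C_1^n$ nonzero Fourier coefficients, and each is bounded by its trace. Hence $\E\|Z\|^{2n}\leq(Ce^n)^{2n}$. Doob's inequality gives
\[
\mathbb P\Big(\sup_{n-1\leq t\leq n}\|B_t-B_{n-1}\|>2Ce^n\Big)\leq4^{-n}.
\]
The Borel-Cantelli lemma yields the second claim. So the Gaussian seminorm $\Xi$ is almost surely finite, and Fernique's theorem yields the first.
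\end{proof}

\subsection{Local parts.}

The next result controls ultraviolet-infrared mixing. The small divisors do not affect degree two. In degree four they delay the decay of the remainder by only $O(\log t)$ scales.

\begin{proposition}\label{local}
For $r=2,4$ there are real linear maps $\cL$, independent of the scale, and $\cR_{t,s}:\cP_s^r\to\cP_t^r$ for $t\leq s$, with $|\cL F|\leq Ce^{(4-r)s}\|F\|_s$ and the following properties.
\begin{enumerate}
\item If $r=2$, then $\cL F\in\R$, $F=(\cL F)P_0+\cR_{t,s}F$ on $E_t$, and $\|\cR_{t,s}F\|_t\leq C\|F\|_s$.
\item If $r=4$, then $\cL F\in\R^2$, $F=P(\cL F)+\cR_{t,s}F$ on $E_t$, and
\[
\|\cR_{t,s}F\|_t\leq C\min\big(1,(1+t)^{5\sigma}e^{t-s}\big)\|F\|_s.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We decompose a single diagram with complex coefficients, and take real parts after integration. Gather the constant letters by means of \eqref{comm}. They multiply to a phase, and all positions $x$ remain within $\ell$ of $0$. A chord with no field letter on one side contributes a constant. So the value has one of the forms
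\[
\zeta\,\tau(w),\qquad\zeta\,\tau(ww'),\qquad\zeta\sum_p\mu(p)\,\tau(wU_p^*)\,\tau(U_pw').
\]
Here $|\zeta|\leq1$, and $w,w'$ are products of two paired letters, possibly in reversed order in the third form. That form occurs when the pairs lie in different faces. Then $\mu$ is the product of the factors of the separating chords, so it satisfies \eqref{adapted} at scale $s$ with some $|z|\leq\ell$.

Define $\cL$ by setting all positions equal to $0$ and keeping only $p=0$. The result is a multiple of $P_0$, $P_1$ or $P_0^2$, and the bound on $\cL$ is clear.

Let $k_t$ be the kernel of $v(e^{-t}\delta)$, where $v\in C_c^\infty$ is even and equals $1$ on the unit ball. On $E_t$ we have $\alpha_x\phi=\int k_t(y-x)\alpha_y\phi\,dy$. Suppose $e^t|x|\leq2$. By \eqref{poisson}, the first and second differences of $k_t$ with step $x$ have norms $O(e^t|x|)$ and $O(e^{2t}|x|^2)$ in $L^1((1+e^t|y|)^2dy)$.

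Let $r=2$. The value is $\zeta\tau(\phi^*\alpha_x\phi)$ with $|x|\leq2\ell$. As $F$ is flip invariant, we may average over $\pm x$. The remainder is then a second difference. We represent it with $k_t$ if $e^t\ell\leq1$, and as a plain combination of three diagrams otherwise. In both cases its norm at scale $t$ is at most $C\ell^2\leq C\|\Gamma\|_s$.

Let $r=4$. The plain difference of $\Gamma$ and its local part has norm at most $C\|\Gamma\|_s$, and we use it when $(1+t)^{5\sigma}e^{t-s}\geq1$. Otherwise, consider first the second form, or the term $p=0$ of the third. If $e^t\ell\leq1$, move the positions to $0$ one at a time using $k_t$, at a cost $Ce^t\ell$. If $e^t\ell>1$, take the plain difference, at a cost $C(e^t\ell)^2$. Both costs are at most $Ce^{t-s}(1+e^s\ell)^2$.

There remain the terms with $0<|p|\leq2e^t$. Each is $\zeta\mu(p)$ times a diagram of size at most $u=\ell+2|y_p|$. By \eqref{dioph} we have $u\geq ce^{-t}(1+t)^{-\sigma}$, so
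\begin{align*}
(1+e^tu)^2&\leq C(1+t)^\sigma e^{t-s}(1+e^su)^2\\
&\leq C'(1+t)^\sigma e^{t-s}(1+e^s\ell)^2(1+e^s|z+y_p|)^2.
\end{align*}
Multiply by $|\mu(p)|$ and sum by Lemma \ref{count}.
\end{proof}

\section{The Effective Potential}\label{S4}

We first compute the flow of the two quartic couplings to second order. We then solve Polchinski's equation near an asymptotically free solution of this flow, omitting at scale $t$ only terms of degree greater than $10(1+t)$.

\subsection{The beta function.}

For $t\leq s$ define quadratic maps of $\R^2$ by
\[
b_{t,s}(g)=\cL\,\cD_t\cQ_s(P(g),P(g)),\qquad\beta_s=\int_0^sb_{t,s}\,dt.
\]
By \eqref{scaling} and Propositions \ref{ops} and \ref{local},
\begin{equation}\label{bts}
|b_{t,s}(g)|\leq Ce^{-2(s-t)}|g|^2.
\end{equation}

\begin{lemma}\label{oneloop}
For $s\leq T-1$ we have $\beta_s=\beta+O(e^{-s})$, where
\[
\beta(\lambda,f)=2\pi^2\big((m+1)\lambda^2,\ 3\lambda^2+2(m+1)\lambda f+mf^2\big).
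\]
\end{lemma}

\begin{proof}
We may assume that $s$ is large. The polynomials $P_1$ and $P_0^2$ are independent on $E_1$, as the fields $(1,0,\dots)$ and $(1+U_p,0,\dots)$ with $|p|=1$ show. So it suffices to evaluate $P(\beta_s(g))$ for fixed $g$ and $\phi\in E_1$.

Write $P=P(g)$. For $t\geq1$, Proposition \ref{local} shows that $P(b_{t,s}(g))$ differs from $\cD_t\cQ_s(P,P)$ at $\phi$ by $O(e^{-t}e^{-2(s-t)})$. For $t\leq1$ both are $O(e^{-2s})$. The first derivatives of $P$ at $\phi$ vanish on the support of $\dot C_s$. Therefore
\[
P(\beta_s(g))=\sum_{a,k,b,l}\dot C_s(k)C_s(l)\big(|\partial_{b,l}\bar\partial_{a,k}P|^2+|\bar\partial_{b,l}\bar\partial_{a,k}P|^2\big)+O(e^{-s}).
\]
Only $l=\pm k+O(1)$ contribute, and for these $C_s(l)=C_s(k)+O(e^{-3s})$. We have $\nabla P=\lambda\phi\phi^*\phi+fP_0\phi$. Let $\psi$ be the field whose only nonzero entry is $U_k$ in place $a$. By Parseval's identity the sum equals, up to $O(e^{-s})$,
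\[
\sum_{a,k}\dot C_s(k)C_s(k)\Big(\|\lambda\psi\phi^*\phi+\lambda\phi\phi^*\psi+fP_0\psi\|_2^2+\|\lambda\phi\psi^*\phi\|_2^2\Big).
\]
By \eqref{comm} the bracket is a combination of finitely many characters $e^{ik\cdot y_p}$. By \eqref{poisson}, those with $p\neq0$ contribute $O(e^{-s})$. The term $p=0$ is found by replacing each $\tau(XU_kYU_k^*)$ by $\tau(X)\tau(Y)$. After summation over $a$ it equals
\[
(m+1)\lambda^2P_1+\big(2\lambda^2+2(m+1)\lambda f+mf^2\big)P_0^2+\lambda^2P_0^2.
\]
Finally, $\sum_k\dot C_s(k)C_s(k)=-2\pi^2\int_0^\infty\chi'\chi+O(e^{-s})=\pi^2+O(e^{-s})$.
\end{proof}

From now on $m\geq10$, so that $m^2-10m+1>0$. Put
\begin{equation}\label{gstar}
g_*=(\lambda_*,f_*)=\frac1{2\pi^2(m+1)}\Big(-1,\ \frac{m+1+\sqrt{m^2-10m+1}}{2m}\Big).
\end{equation}
The ratio $x=f_*/\lambda_*$ solves $mx^2+(m+1)x+3=0$, and hence $\beta(g_*)=-g_*$. Thus $\ep_tg_*$ solves $\dot g=\beta(g)$, where
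\[
\ep_t=\frac1{t+t_0},\qquad t_0\geq1.
\]
The matrix $\Lambda=\beta'(g_*)$ is triangular. Its eigenvalues are $-2$ and $-\gamma$, where $\gamma=1-\sqrt{m^2-10m+1}/(m+1)\in(0,1)$. We define a solution $w=\mathcal Ih$ of $\dot w=\ep_t\Lambda w+h$ on the two eigenspaces by
\[
\ep_t^2\int_0^t\ep_s^{-2}h_s\,ds,\qquad-\ep_t^\gamma\int_t^\infty\ep_s^{-\gamma}h_s\,ds,
\]
respectively. If $|h_t|\leq\ep_t^{2.2}$, then $|(\mathcal Ih)_t|\leq C\ep_t^{1.2}$.

\subsection{Solution of the flow equation.}

For a series $V_t=\sum_{r\geq2}V_t^r$ with $V_t^r\in\cP_t^r$, set
\[
G_t^r=\cD_tV_t^{r+2}-\sum_{i+j=r+2}\cQ_t(V_t^i,V_t^j).
\]

\begin{theorem}\label{flow}
Let $\rho$ be large, and let $t_0$ be large in terms of $\rho$. For every $T\in[1,\infty]$ there is such a series, independent of $\rho$, with the following properties.
\begin{enumerate}
\item For all $t\geq0$,
\begin{gather*}
\|V_t^2\|_t\leq\ep_t^{0.7},\qquad\|V_t^4-\ep_tP(g_*)\|_t\leq C\ep_t^{1.1},\\
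\|V_t^6\|_t\leq\ep_t^{1.9},\qquad\sum_{r\geq8}\rho^r\|V_t^r\|_t\leq\ep_t^{2.8}.
\end{gather*}
\item For $t\leq t'\leq T+1$ we have $V_t^r-V_{t'}^r=\int_t^{t'}1_{r\leq10(1+s)}G_s^r\,ds$ on $E_t$.
\item If $T<\infty$, then $V_t$ has degree at most $10(T+2)$, and $V_{T+1}=\kappa_TP_0+P(\lambda_T,f_T)$ with
\[
(\lambda_T,f_T)=\ep_Tg_*+O(\ep_T^{1.1}),\qquad\kappa_T=O(e^{2T}\ep_T).
\]
\item As $T\to\infty$, the series converges to the one for $T=\infty$ in the norm $\sup_t\sum_r\rho^r\|V_t^r\|_t$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The equations.} Write $V^2=M$ and $V^4=P(g)+X+Y$, and put
\[
A_s=\cD_sV_s^6-2\cQ_s(M_s,X_s+Y_s),\qquad J_s=\cD_s(P(g_s)+X_s)-\cQ_s(M_s,M_s).
\]
Then $G^4=A-2\cQ(M,P(g))$ and $G^2=J+\cD Y$. We shall solve
\begin{align}
V_t^r&=\int_t^\infty1_{r\leq10(1+s)}G_s^r\,ds,\qquad r\geq6,\label{e1}\\
X_t&=-2\int_t^{t+2}\cQ_s(M_s,P(g_s))\,ds,\qquad Y_t=\int_t^\infty\cR_{t,s}A_s\,ds,\label{e2}\\
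M_t&=-P_0\int_0^t\cL G_s^2\,ds+\int_t^{t+2}\cR_{t,s}J_s\,ds+\int_t^\infty\cR_{t,s}\cD_sY_s\,ds,\label{e3}\\
\dot g_t&=-\cL A_t+1_{t>T+1}\,\beta(g_t).\label{e4}
\end{align}
The last term of \eqref{e4} serves only to continue $g$ beyond the cutoff.

These equations imply (2), provided that the two integrands which we cut off at $s=t+2$ vanish on $E_t$ for $s\geq t+2$. The polynomial $M_s$ is diagonal in the frequencies, so $\cQ_s(M_s,\cdot)$ does vanish on $E_t$. Next, $P(g_s)+X_s$ is a combination of $P_1$ and $P_0^2$ in which at most one letter carries a multiplier, and this multiplier vanishes on $E_t$. Apply $\cD_s$ and restrict to $E_t$. Terms with the multiplier on an uncontracted letter vanish, and so do contractions between the two traces of $P_0^2$. In all other terms the contracted letters are adjacent, and $U_k$ cancels $U_k^*$. Hence $J_s$ is a multiple of $P_0$ on $E_t$. Evaluation at a constant field shows that the multiple is $\cL J_s$. So $\cR_{t,s}J_s=0$ on $E_t$.

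\emph{The equation for $g$.} Given \eqref{e1}, we have $-\cL A_t=\int_t^\infty b_{t,s}(g_s)\,ds+h_t$, where
\[
h_t=2\cL\cQ_t(M_t,X_t+Y_t)-\int_t^\infty\cL\cD_t\big(G_s^6+\cQ_s(P(g_s),P(g_s))\big)\,ds.
\]
Let $d_s=\beta_s-1_{s\leq T+1}\beta$. By Lemma \ref{oneloop}, $|d_s|\leq C(e^{-s}+1_{|s-T|\leq1})$. Define
\[
j_t=\int_t^\infty\Big(\int_0^tb_{t',s}(g_s)\,dt'-d_s(g_s)\Big)ds.
\]
Differentiating $j$, we see that \eqref{e4} is equivalent to $\frac d{dt}(g-j)=\beta(g)+h$. Since $\beta$ is quadratic, this holds if
\begin{equation}\label{e5}
g-\ep g_*=j+\mathcal I\big(\ep\Lambda j+\beta(g-\ep g_*)+h\big).
\end{equation}

\emph{The contraction.} Regard the right sides of \eqref{e1}, \eqref{e2}, \eqref{e3} and \eqref{e5} as a map on Borel families. Give each unknown the norm $\sup_t\ep_t^{-a}\|\cdot\|_t$, with $a$ as follows:
\[
\begin{array}{c|cccccc}
&g-\ep g_*&M&X&Y&V^6&V^r\ (r\geq8)\\ \hline
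a&1.1&0.7&1.6&1.8&1.9&2.8
\end{array}
\]
Sum the norms of the $V^r$, $r\geq8$, with weights $\rho^r$, and take the maximum of the six resulting numbers. We estimate the image of the unit ball.

For $r\leq10(1+s)$ the quantity $(r+2)^8e^{-3s}$ is bounded, so Proposition \ref{ops} gives
\[
\|G_s^r\|_s\leq Cr\Big(\|V_s^{r+2}\|_s+\sum_{i+j=r+2}\|V_s^i\|_s\|V_s^j\|_s\Big).
\]
By \eqref{scaling}, the integration in \eqref{e1} gains a factor $1/(r-4)$, which cancels the factor $r$. For $r\geq8$ each product carries at least the power $\ep_s^{2.9}$. So the last component of the image has norm at most $C\rho^{-2}+C_\rho\ep_0^{0.1}$.

For the other components we use \eqref{bts}, Proposition \ref{local}, and the bound $\int_0^te^{2(s-t)}\ep_s\,ds\leq C\ep_t$.
\begin{itemize}
\item We have $G^6=-\cQ(P(g),P(g))+O(\ep^{2.6})$. So the new $V^6$ is $O(\ep^2)$.
\item The new $X$ is $O(\ep^{1.7})$.
\item We have $A=O(\ep^{1.9})$. The factor in Proposition \ref{local}(2) has integral $O(\log(2+t))$ over $s\geq t$. So the new $Y$ is $O(\ep^{1.85})$.
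\item We have $J=O(\ep)$ and $\cD Y=O(\ep^{1.8})$. So the new $M$ is $O(\ep^{0.8})$.
\item We have $j=O(\ep^2)$, $h=O(\ep^{2.3})$ and $\beta(g-\ep g_*)=O(\ep^{2.2})$. So the new $g-\ep g_*$ is $O(\ep^{1.2})$.
\end{itemize}
Each exponent exceeds the one in the table by at least $0.05$. The map is a quadratic polynomial and all the estimates are multilinear, so they bound its Lipschitz constant as well. Thus both the norm of the image and the Lipschitz constant are at most $C\rho^{-2}+C_\rho\ep_0^{0.05}$, which we can make smaller than $\frac12$.

There is therefore a unique fixed point in the ball, and it satisfies (1) and (2). The equations do not involve $\rho$, and the balls decrease as $\rho$ grows, so the fixed point does not depend on $\rho$. Since $\cD_s$ and $\cQ_s$ vanish for $s\geq T+1$, only $P(g)$ and the first term of \eqref{e3} remain at $t=T+1$. This gives (3).

\emph{Dependence on the cutoff.} The argument also works with $2.85$ in place of $2.8$, so the fixed point obeys this stronger bound. At the fixed point for $T=\infty$, every integrand above therefore has a power of $\ep_s$ to spare. The maps for $T$ and for $\infty$ differ only in integrands at times $s\geq T-1$. Hence their values at this point differ by $O(\ep_T^{0.01})$. Both maps are contractions with constant $\frac12$, so their fixed points also differ by $O(\ep_T^{0.01})$. This proves (4).
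\end{proof}

\section{The Continuum Limit and Asymptotic Freedom}\label{S5}

We now use the effective potential as the drift of a diffusion in the scale parameter. This expresses $\nu_T$ through a bounded weight and allows the cutoff to be removed.

\subsection{Removal of the cutoff.}

Let $H^{-s}$ be the Hilbert space of fields with $\sum\langle p\rangle^{-2s}|\hat\phi_a(p)|^2<\infty$.

\begin{theorem}\label{main}
Let $\theta$ satisfy \eqref{dioph}, as almost every $\theta$ does, and let $m\geq10$. There is $R_0$ such that the following holds for every $R\geq R_0$ and all sufficiently large $t_0$. With the parameters $\kappa_T,\lambda_T,f_T$ of Theorem \ref{flow}, the measures $\nu_T$ converge as $T\to\infty$ to a probability measure $\nu$. The convergence is weak on $H^{-s}$ for each $s>1$, and all moments of the Fourier coefficients converge. The measure $\nu$ is invariant under $\T^4\times U(m)$. Moreover,
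\[
\nu(\|\phi\|_*>u)\leq Ce^{-cu^2},\qquad\limsup_{t\to\infty}e^{-t}\|\chi_t\phi\|\leq\frac{R_0}4\quad\nu\text{-almost surely},
\]
where $c,C>0$ do not depend on $R$ or $t_0$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{flow} with $\rho\geq3me^2R$, and set $H_t=\sum_{r>10(1+t)}G_t^r$. For $t\leq T+1$ we have on $E_t$
\begin{equation}\label{hjb}
\partial_tV_t+\cD_tV_t-\cQ_t(V_t,V_t)=H_t+\cD_tV_t^2,
\end{equation}
and the last term does not depend on the field. For $\phi\in E_t$ with $\|\phi\|\leq3Re^t$, Proposition \ref{ops}, \eqref{kernel} and \eqref{eval} give
\begin{equation}\label{small}
\begin{split}
\|\dot C_t\nabla V_t(\phi)\|&\leq C_\rho e^t\ep_t^{0.7},\\
|H_t(\phi)|&\leq C_\rho\ep_te^{4t}\sup_{r>10(1+t)}r^{10}e^{-r}\leq C'_\rho\ep_te^{-t}.
\end{split}
\end{equation}
On the same ball $\nabla V_t$ is Lipschitz, uniformly in $T$ and locally uniformly in $t$.

\emph{The diffusion.} Let $\eta$ be a Lipschitz function with values in $[0,1]$, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. For each $T\leq\infty$ let $\Phi^T$ solve
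\begin{equation}\label{sde}
\Phi_t^T=B_t^T-\int_0^t\eta\Big(\frac{\|\Phi_s^T\|}{Re^s}\Big)\,\dot C_s\nabla V_s(\Phi_s^T)\,ds.
\end{equation}
On bounded time intervals this is a finite-dimensional equation with bounded Lipschitz drift. Each Fourier coefficient is eventually constant. This defines a field $\Phi_\infty^T$, and $\chi_t\Phi_\infty^T=\chi_t\Phi_{t+1}^T$. We take $t_0$ so large that the second bound in \eqref{small} has integral at most $1$, and that
\begin{equation}\label{shift}
\|\Phi_t^T-B_t^T\|\leq C_\rho e^t\ep_t^{0.7}\leq e^t.
\end{equation}
Write $\Phi=\Phi^\infty$. By Theorem \ref{flow}(4) and Gronwall's lemma, $\Phi^T\to\Phi$ uniformly on bounded time intervals.

For a path $\Psi$ put
\[
a_t(\Psi)=e^{-t}\|\chi_t\Psi_\infty\|,\qquad a_t'(\Psi)=e^{-t}\|\Psi_t-\chi_t\Psi_\infty\|,
\]
and let $a,a'$ be the suprema over $t$. By Corollary \ref{gauss} and \eqref{shift} there is a constant $K_1$, independent of $R$ and $t_0$, such that almost surely
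\begin{equation}\label{tails}
\sup_T\,(a+a')(\Phi^T)\leq K_1(1+\Xi),\qquad\limsup_{t\to\infty}\,\sup_T\,(a_t+a_t')(\Phi^T)\leq K_1.
\end{equation}
Choose $R_0\geq4K_1$ so that $K_1(1+\Xi)\leq R_0/2$ with probability at least $\frac12$. Put
\[
\Theta(\Psi)=1_{a(\Psi)\leq R}\;\eta\big(3a'(\Psi)/R\big).
\]
If $\Theta(\Psi)\neq0$, then $\|\Psi_t\|\leq2Re^t$ for all $t$.

\emph{A formula for $\nu_T$.} Let $T<\infty$. The field $B_\infty^T=B_{T+1}^T$ has law $\gamma_T$. It is uncorrelated with the process $B_t^T-\chi_tB_\infty^T$, and hence independent of it. So the second factor of $\Theta$ affects only the normalization, and $\int F\,d\nu_T$ is a constant multiple of
\[
\E\big[F(B_\infty^T)\,\Theta(B^T)\,e^{-V_{T+1}(B^T_{T+1})}\big].
\]
Apply It\^o's formula on each of the finitely many intervals where $E_t$ is constant. By \eqref{hjb},
\[
V_{T+1}(B_{T+1}^T)=2\,\mathrm{Re}\int\langle\nabla V_t(B_t^T),dB_t^T\rangle+\int\big(\cQ_t(V_t,V_t)+H_t\big)(B_t^T)\,dt+\text{const}.
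\]
On the event $\Theta(B^T)\neq0$, the stochastic integral and the term $\cQ_t$ add up to minus the logarithm of the Girsanov density of \eqref{sde}. Consequently
\begin{equation}\label{repr}
\int F\,d\nu_T=\frac{\E[F(\Phi_\infty^T)\,w_T]}{\E[w_T]},\qquad w_T=\Theta(\Phi^T)\exp\Big(-\int_0^\infty H_t(\Phi_t^T)\,dt\Big),
\end{equation}
where $w_T=0$ if $\Theta(\Phi^T)=0$. We have $0\leq w_T\leq e$ and $\E w_T\geq1/(2e)$. We define $\nu$ by \eqref{repr} with $T=\infty$.

\emph{Convergence.} By \eqref{tails}, the quantities $a_t(\Phi^T)$ and $a_t'(\Phi^T)$ are below $R/2$ after a random time which does not depend on $T$. Hence $\max(a(\Phi^T),R/2)$ and $\max(a'(\Phi^T),R/2)$ converge to their values at $\Phi$.

If $a(\Phi)=R$, then $\sup_{t\leq n}a_t(\Phi)=R$ for some integer $n$. This supremum is a seminorm of finitely many coefficients, whose law has a density by Girsanov's theorem. So the event $a(\Phi)=R$ is null, and $\Theta(\Phi^T)\to\Theta(\Phi)$ almost surely. With \eqref{small} and Theorem \ref{flow}(4) we obtain $w_T\to w_\infty$ almost surely.

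The ball $\|\phi\|_*\leq R$ is compact in $H^{-s}$ for $s>1$, and its topology is that of coefficientwise convergence. Dominated convergence in \eqref{repr} now proves that $\nu_T\to\nu$, together with all moments. Each $\nu_T$ is invariant under $\T^4\times U(m)$, hence so is $\nu$. Finally, $\nu$ is at most $2e^2$ times the law of $\Phi_\infty$. The last two claims therefore follow from \eqref{tails} and Corollary \ref{gauss}.
\end{proof}

\subsection{The running coupling.}

A measure carried by a ball fails to be Gaussian for a trivial reason. The next theorem shows that $\nu$ is interacting in a way which no conditioning of a free field can imitate.

Let $u_1,\dots,u_4\in C_c^\infty(\R^4\setminus\{0\})$ be real functions with disjoint supports. For an integer $n$ put $\phi^{(i)}=u_i(e^{-n}\delta)\phi$, and define
\[
O_n(\phi)=e^{-4n}\,\tau\big(\phi^{(1)*}\phi^{(2)}\phi^{(3)*}\phi^{(4)}\big),\qquad
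I=\int\prod_{i=1}^4\frac{u_i(\xi_i)}{|\xi_i|^2}\,d\xi_1\,d\xi_2\,d\xi_3,
\]
where $\xi_4=\xi_1-\xi_2+\xi_3$.

\begin{theorem}\label{af}
For $\nu$-almost every $\phi$,
\[
\lim_{n\to\infty}e^{-2n}\tau(\phi^{(1)*}\phi^{(1)})=m\int\frac{u_1(\xi)^2}{|\xi|^2}\,d\xi,\qquad
\lim_{n\to\infty}n\,O_n(\phi)=\frac{m^2}{2\pi^2(m+1)}\,I.
\]
The measure $\nu$ is singular with respect to every probability measure under which the vectors $\hat\phi(p)$ are independent and symmetric. In particular it is singular with respect to every $\T^4\times U(m)$-invariant Gaussian measure.
\end{theorem}

\begin{proof}
By \eqref{repr} it suffices to prove the limits for $\phi=\Phi_\infty$. The first holds for $B_\infty$ by Chebyshev's inequality and the Borel-Cantelli lemma. It passes to $\Phi_\infty$ by \eqref{shift}.

Since the supports are disjoint, $\cD_tO_n=0$. It\^o's formula gives
\[
O_n(\Phi_\infty)=N_n-2\int\eta\Big(\frac{\|\Phi_t\|}{Re^t}\Big)\,\cQ_t(O_n,V_t)(\Phi_t)\,dt,
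\]
where $N_n$ is a stochastic integral, and only times $|t-n|\leq C$ contribute. At these times $O_n$ is a formal polynomial with $\|O_n\|_t\leq Ce^{-4n}$, by \eqref{poisson}. Hence \eqref{eval} and Corollary \ref{gauss} give $\E|N_n|^2\leq Ce^{-4n}$, and $nN_n\to0$ almost surely.

Almost surely the factor $\eta$ equals $1$ for large $t$. Put $F_t=\cQ_t(O_n,V_t^2+\ep_tP(g_*))$. Theorem \ref{flow}(1), Proposition \ref{ops}, \eqref{eval} and \eqref{shift} show that almost surely
\[
\cQ_t(O_n,V_t)(\Phi_t)=F_t(\Phi_t)+O(\ep_t^{1.1})=F_t(B_t)+O(\ep_t^{1.1}).
\]
By \eqref{eval} the gradients of $F_t$ and $\bar F_t$ at $B_t$ are $O(e^{-t}(1+\Xi)^5)$. The covariance of $B_t$ is at most $1$, so the Gaussian Poincar\'e inequality gives $\mathrm{Var}\,F_t(B_t)\leq Ce^{-2t}$. We may therefore replace $F_t(B_t)$ by its mean, with an almost sure error $o(1/n)$ in the integral.

The four letters of $O_n$ cannot be paired with each other in Wick's formula. Hence $\cQ_t(O_n,V_t^2)$ and $O_n\cD_tP(g_*)$ have mean zero at $B_t$. By It\^o's formula for the product $O_nP(g_*)$, we get for large $s$
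\[
2\int\E\,\cQ_t(O_n,P(g_*))(B_t)\,dt=\E\big[O_n(B_s)\,P(g_*)(B_s)\big].
\]
As $\ep_t=1/n+O(n^{-2})$, it remains to show that the right side tends to $\lambda_*m^2I$.

Let $p_1,\dots,p_4$ be the frequencies of the fields $\phi^{(i)}$ in $O_n$, so that $k=p_2-p_1=p_3-p_4$. The term $P_0^2$ contributes nothing, since it would force two of them to coincide. There are four pairings with $P_1$. Two have index factor $m^2$ and phase $1$, and each gives a Riemann sum for $m^2I$. The other two have index factor $m$ and phase $e^{i(p_3-p_1)\cdot y_k}$. In these we sum over $p_1$ by \eqref{poisson}, with $k$ and $p_3$ fixed, and then over $k$ by Lemma \ref{count}. They are $O(n^{4\sigma}e^{-4n})$. The coefficient of $P_1$ is $\lambda_*/2$, so the limit is $\lambda_*m^2I$. With \eqref{gstar} this proves the second formula.

Finally, let the $u_i$ be nonnegative bumps at the vertices of a parallelogram, so that $I>0$. Suppose that the $\hat\phi(p)$ are independent and symmetric. For a large fixed $L$ the variables $O_{Ln}$ are then independent. They are also symmetric, as one sees by changing the signs of the coefficients in $\phi^{(1)}$. Almost surely infinitely many of them have nonpositive real part, and this event is $\nu$-null. Every invariant Gaussian measure has independent symmetric coefficients.
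\end{proof}

\begin{remark}
The condition $m\geq10$ is used only in \eqref{gstar}. Along a solution of $\dot g=\beta(g)$ the ratio $x=f/\lambda$ satisfies $\dot x=2\pi^2\lambda(mx^2+(m+1)x+3)$. For $1\leq m\leq9$ this quadratic has no real root, and $x$ blows up in finite time whenever $\lambda<0$. The threshold $5+2\sqrt6$ is the one known from rectangular matrix models (cf. \cite{BGH}). Our theorems say nothing about $m\leq9$, and in particular nothing about the Weyl factor without matter.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ADC} M. Aizenman, H. Duminil-Copin, \emph{Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models}, Ann. of Math. 194 (2021).

\bibitem{BG} N. Barashkov, M. Gubinelli, \emph{A variational method for $\Phi^4_3$}, Duke Math. J. 169 (2020).

\bibitem{BGH} D. Benedetti, R. Gurau, S. Harribey, \emph{Long-range multi-scalar models at three loops}, arXiv:2007.04603.

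\bibitem{CC} A. Chamseddine, A. Connes, \emph{The spectral action principle}, Comm. Math. Phys. 186 (1997).

\bibitem{CM} A. Connes, H. Moscovici, \emph{Modular curvature for noncommutative two-tori}, J. Amer. Math. Soc. 27 (2014).

\bibitem{CT} A. Connes, P. Tretkoff, \emph{The Gauss-Bonnet theorem for the noncommutative two torus}, in Noncommutative Geometry, Arithmetic, and Related Topics, Johns Hopkins Univ. Press, 2011.

\bibitem{DPV} D. D'Ascanio, P. Pisani, D. V. Vassilevich, \emph{Renormalization on noncommutative torus}, arXiv:1602.01479.

\bibitem{DFG} F. C. De Vecchi, L. Fresta, M. Gubinelli, \emph{A stochastic analysis of subcritical Euclidean fermionic field theories}, arXiv:2210.15047.

\bibitem{Du} P. Duch, \emph{Construction of Gross-Neveu model using Polchinski flow equation}, arXiv:2403.18562.

\bibitem{FK2} F. Fathizadeh, M. Khalkhali, \emph{Scalar curvature for the noncommutative two torus}, arXiv:1110.3511.

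\bibitem{FK} F. Fathizadeh, M. Khalkhali, \emph{Scalar curvature for noncommutative four-tori}, arXiv:1301.6135.

\bibitem{GK} K. Gaw\c edzki, A. Kupiainen, \emph{Non-trivial continuum limit of a $\phi^4_4$ model with negative coupling constant}, Nuclear Phys. B 257 (1985).

\bibitem{GIV} V. Gayral, B. Iochum, D. V. Vassilevich, \emph{Heat kernel and number theory on NC-torus}, arXiv:hep-th/0607078.

\bibitem{GJKW} V. Gayral, J.-H. Jureit, T. Krajewski, R. Wulkenhaar, \emph{Quantum field theory on projective modules}, arXiv:hep-th/0612048.

\bibitem{GO} A. Gonz\'alez-Arroyo, M. Okawa, \emph{Twisted-Eguchi-Kawai model: a reduced model for large-$N$ lattice gauge theory}, Phys. Rev. D 27 (1983).

\bibitem{GW} H. Grosse, R. Wulkenhaar, \emph{Renormalisation of $\phi^4$-theory on noncommutative $\R^4$ in the matrix base}, arXiv:hep-th/0401128.

\bibitem{GM} A. Guionnet, E. Maurel-Segala, \emph{Combinatorial aspects of matrix models}, ALEA 1 (2006).

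\bibitem{tH} G. 't Hooft, \emph{Rigorous construction of planar diagram field theories in four dimensional Euclidean space}, Comm. Math. Phys. 88 (1983).

\bibitem{KW} W. Kalau, M. Walze, \emph{Gravity, non-commutative geometry and the Wodzicki residue}, J. Geom. Phys. 16 (1995).

\bibitem{Ka} D. Kastler, \emph{The Dirac operator and gravitation}, Comm. Math. Phys. 166 (1995).

\bibitem{Ko} C. Kopper, \emph{Asymptotically free solutions of the scalar flow equations}, arXiv:2610.06165.

\bibitem{LRS} J. Lebowitz, H. Rose, E. Speer, \emph{Statistical mechanics of the nonlinear Schr\"odinger equation}, J. Stat. Phys. 50 (1988).

\bibitem{Dyn} \emph{Local well-posedness of the multicomponent dynamical $\Phi^4_4$}, preprint, arXiv:2612.22239.

\bibitem{MRS} S. Minwalla, M. Van Raamsdonk, N. Seiberg, \emph{Noncommutative perturbative dynamics}, J. High Energy Phys. 02 (2000), 020.

\bibitem{Po} J. Polchinski, \emph{Renormalization and effective Lagrangians}, Nuclear Phys. B 231 (1984).

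\bibitem{Ri} V. Rivasseau, \emph{Construction and Borel summability of planar 4-dimensional Euclidean field theory}, Comm. Math. Phys. 95 (1984).

\bibitem{Si} A. Sitarz, \emph{Wodzicki residue and minimal operators on a noncommutative 4-dimensional torus}, J. Pseudo-Differ. Oper. Appl. 5 (2014).

\bibitem{Sy} K. Symanzik, \emph{A field theory with computable large-momenta behaviour}, Lett. Nuovo Cimento 6 (1973).

\end{thebibliography}

\end{document}
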